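# The optimal island in the parabolic Anderson model is unique for every ρ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the variational problem governing intermittency in the parabolic Anderson model with double-exponential tails has a unique solution up to shifts, for every parameter $\rho>0$ and in every dimension. This was known only for large $\rho$ (Gärtner and den Hollander, 1999) and was conjectured in general. The proof fixes a gauge for the translation mode, continues the gauge parameter to complex values, and counts solutions by the argument principle. The same method shows that the Chirikov standard map has exactly two increasing connecting orbits from $0$ to $2\pi$, both transversal, for every $k>0$.

## 1. Introduction

### The problem and what was known

The parabolic Anderson model is the equation $\partial_tu=\Delta u+\xi u$ on $\mathbb Z^d$ with an i.i.d. potential $\xi$. Suppose that $\operatorname{Prob}(\xi(0)>r)=\exp(-e^{r/\rho})$. The solution then concentrates on islands whose shape is governed by the problem

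$$-\chi_d=\sup\Big\{\lambda(V):\sum_xe^{V(x)/\rho}\le1\Big\},\tag{1}$$

where $\lambda(V)$ is the top of the spectrum of $\Delta+V$. By [GKM, Proposition 1.1(a), (3.21), (3.22)], the supremum is attained, and the maximizers are exactly the functions $V=\rho\log w^2$ where $w$ is a minimizer of

$$\chi_d=\min_{w\ge0,\ \|w\|_2=1}E_d(w),\qquad E_d(w)=\sum_{\text{edges }\{x,y\}}(w(x)-w(y))^2-\rho\sum_xw(x)^2\log w(x)^2.\tag{2}$$

For $d=1$, a multiple $v$ of a minimizer solves

$$v_{n+1}-2v_n+v_{n-1}+2\rho\,v_n\log v_n=0,\qquad n\in\mathbb Z.\tag{3}$$

Gärtner and den Hollander [GH, Theorem 2] proved that, **for large $\rho$**, the minimizer is unique up to shifts and has a single-point maximum. Gärtner, König and Molchanov impose this property as Assumption (M) and record its validity for all $\rho$ as an open question [GKM, §1.3]. Biskup, König and dos Santos also assume it, noting that it "is conjectured to hold for all $\rho>0$, but has so far only been proved for $\rho$ large enough" [BKS, §2.5].

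### New results

Call a sequence *unimodal* if it is nondecreasing up to some index and nonincreasing afterwards.

**Theorem A.** *Let $\rho>0$.*

*(a) Up to shifts, (3) has exactly two positive unimodal solutions tending to $0$ at $\pm\infty$. One is site-centred: $v^{\rm s}_{-n}=v^{\rm s}_n$ and $v^{\rm s}_0>v^{\rm s}_1>\cdots$. The other is bond-centred: $v^{\rm b}_{1-n}=v^{\rm b}_n$.*

*(b) For every $d\geq 1$, the minimizers of (2) are exactly the shifts of $(v^{\rm s}/\|v^{\rm s}\|_2)^{\otimes d}$. Hence (1) has a unique maximizer up to shifts, and it has a single-point maximum.*

*(c) The Hessian $\mathcal L=-\Delta-2\rho(\log v+1)$ is coercive on $v^\perp$ for $v=v^{\rm s}$. It has a negative direction in $v^\perp$ for $v=v^{\rm b}$.*

Thus the geometric characterization of intermittency [GKM, Theorem 1.2] and the limiting-profile theorem of [BKS, §2.5] hold without their uniqueness hypotheses.

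The second result concerns the standard map $(x,p)\mapsto(x+p+k\sin x,\ p+k\sin x)$. Its orbits are the Frenkel–Kontorova equilibria

$$x_{n+1}+x_{n-1}=2x_n+k\sin x_n.\tag{4}$$

A *kink* is a strictly increasing solution with limits $0$ and $2\pi$.

**Theorem B.** *For every $k>0$ there are exactly two kinks up to shifts, one with $x_{-n}=2\pi-x_n$ and one with $x_{1-n}=2\pi-x_n$. Along both, the unstable manifold of $(0,0)$ and the stable manifold of $(2\pi,0)$ intersect transversally.*

For sufficiently small $k$, transversality follows from Lazutkin's splitting formula, proved by Gelfreich [Ge]; see [BGM] for recent extensions. Other methods apply away from the integrable limit [AA, Fo]. I know of no earlier proof covering all $k>0$. Our argument does not give the size of the splitting.

### Method

Our setting resembles the one in which Dörich and Henning [DH] analyse discrete Ginzburg–Landau minimizers. A continuous symmetry makes the Hessian degenerate, so they impose one scalar gauge condition and work where the linearized problem is invertible.

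Problem (2) has the same structure. For $d=1$ it is, up to constants, the mass-lumped linear finite element discretization of $\int |u'|^2-u^2\log u^2$ with mesh width $\sqrt\rho$. The continuum minimizers are the translates of a Gaussian. Our gauge condition prescribes the value at one site, and we solve the resulting half-line problem for every $\rho$.

Unlike in [DH], the discretization breaks the symmetry, so one scalar equation for the gauge parameter remains. It is nearly degenerate for small $\rho$. The new step is to make the gauge parameter complex. The Schur complement of the gauge-fixed Hessian then has an imaginary part of fixed sign, and this bounds the number of zeros of the remaining equation.

The use of Pick functions for a functional equation is in the spirit of Epstein [Ep]. Lemma 5 is modelled on subordination in free probability [Bi]. Complex continuation of separatrices is central to Lazutkin's method.

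## 2. Two tools

Write $\mathbb C_\pm$ for the open upper and lower half-planes, and $D_s=\mathbb C\setminus(-\infty,s]$.

**Lemma 1.** *Let $y_{n+1}+y_{n-1}=q_ny_n$ for $n\ge1$.*

*(a) The numbers $K_n=\operatorname{Im}(y_n\bar y_{n+1})$ satisfy $K_{n-1}-K_n=|y_n|^2\operatorname{Im}q_n$. If $y_0\ne0$, $y_n\to0$ and all $\operatorname{Im}q_n\ge0$, then $\operatorname{Im}(y_1/y_0)\le0$. The same holds with both inequalities reversed.*

*(b) If $y$ is real, all $q_n>2$, $y_0=0$ and $y_n\to0$, then $y\equiv0$.*

*Proof.* For (a), multiply by $\bar y_n$, take imaginary parts and sum. For (b), evaluate the recurrence at a maximum of $|y_n|$. ∎

Let $\Omega$ be a Jordan domain with piecewise smooth boundary. Let $\Psi$ be continuous on $\overline\Omega$, with finitely many zeros, each of one of the following types.

- An interior zero of order $\mu$, near which $\Psi$ is holomorphic. Its *weight* is $2\pi\mu$.
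- A boundary zero $p$ with interior angle $\theta>0$, at which $\Psi(z)\sim A(z-p)^\mu$ with $A\neq0$ and $\mu>0$. Its *weight* is $\theta\mu$.

**Lemma 2.** *The total weight equals the sum of the increments of $\arg\Psi$ along the zero-free open arcs of $\partial\Omega$, traversed counterclockwise.*

*Proof.* Remove small discs around the zeros. The total increment of $\arg\Psi$ along the boundary of the remaining region is zero. Let the radii tend to zero. ∎

A boundary arc on which $\Psi$ is real, or purely imaginary, contributes $0$. If $\Psi=FQ$ on an arc, with $F$ real and $Q$ continuous and nonzero, the arc contributes the increment of $\arg Q$.

In our applications $\Psi\not\equiv0$, and near each zero $p$ it is a convergent power series in $z-p$ or in $\sqrt{z-p}$. The hypotheses then follow from the identity theorem. One exceptional corner in Section 6 is treated directly.

## 3. The gauge-fixed problem

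Put $b=2\rho$ and $v_n=e^{2/b}y_n$, with $y_n=e^{-t_n}$. Equation (3) becomes

$$y_{n+1}+y_{n-1}=b\,t_ny_n.\tag{5}$$

We construct a decaying solution on $n\ge0$ with prescribed $t_0=t$, in the form $t_{n+1}=G(t_n)$.

We use a consequence of the Nevanlinna representation. If a holomorphic map $\mathbb C_+\to\mathbb C_+$ has bounded imaginary part and extends holomorphically, with real values, across $(s,\infty)$, then its first derivative is positive and its second derivative is negative on $(s,\infty)$.

**Lemma 3.** *There are $t_*\in\mathbb R$ and a holomorphic function $P$ on $D_{t_*}$, positive on $(t_*,\infty)$ and with $0<\operatorname{Im}P<\pi$ on $\mathbb C_+$, such that the functions*

$$G(t)=t+P(t),\qquad r(t)=e^{-P(t)},\qquad \ell(t)=bt-r(t)$$

*have the following properties.*

*(a) $\ell(G(t))=1/r(t)$ and $|r|\le1/b$.*

*(b) $t_c:=G(t_*+)>t_*$, and $\sigma:=\inf\{t>t_*:\ell(t)>0\}$ lies in $[t_*,t_c)$.*

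*(c) The function $H(z)=z-\log\ell(z)$ on $D_\sigma$ satisfies $H\circ G=\mathrm{id}$, $H''>0$ on $(\sigma,\infty)$, $H(t_c)=t_*$ and $H'(t_c)=0$.*

*(d) Near $t_*$, $G(t)=t_c+\gamma\sqrt{t-t_*}+\cdots$ is a convergent power series in $\sqrt{t-t_*}$, with $\gamma>0$.*

*Proof.* Using the principal logarithm, set $P_0=0$ and

$$P_{N+1}(t)=\log\Big(b\,(t+P_N(t))-e^{-P_N(t+P_N(t))}\Big).$$

By induction, $P_N$ is holomorphic on $D_{2/b}$, is nonnegative and nondecreasing on $(2/b,\infty)$, and has $0\le\operatorname{Im}P_N<\pi$ on $\mathbb C_+$. Indeed, the argument of the logarithm lies in $\mathbb C_\pm$ for $t\in\mathbb C_\pm$, and exceeds $1$ for $t>2/b$.

On $(2/b,\infty)$, induction also gives $P_N\le P_{N+1}$. Hence $e^{P_N}\le b(t+P_N)$, which bounds $P_N(t)$. The $P_N$ take values in a strip, so by Vitali's theorem they converge locally uniformly on $D_{2/b}$. The limit satisfies $P(t)\ge\log(bt-1)$ for $t>2/b$, so it is positive there and nonconstant. Therefore $0<\operatorname{Im}P<\pi$ on $\mathbb C_+$, and $e^P=\ell\circ G$.

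Let $t_*$ be the infimum of those $s$ for which $P$ extends holomorphically to $D_s$ and is positive on $(s,\infty)$. It is finite by Liouville's theorem. The identity $e^P=\ell\circ G$ persists on $D_{t_*}$. For $t\in\mathbb C_+$ and $\theta=\operatorname{Im}P(t)$,

$$|e^{P(t)}|\sin\theta=\operatorname{Im}\ell(G(t))\ge b\operatorname{Im}G(t)\ge b\theta .$$

This proves (a).

On $(t_*,\infty)$ we have $P'>0$ and

$$e^PP'=\big(b+r(G)P'(G)\big)(1+P').$$

Suppose $P(t_*+)=0$, so that $G(t)\downarrow t_*$ as $t\downarrow t_*$. The identity gives $r(G)P'(G)<e^P$, so $P'$ is bounded near $t_*$. It then gives $\liminf P'\ge b+\liminf P'$ as $t\downarrow t_*$, which is absurd. So $t_c>t_*$. The function $\ell$ is increasing and $\ell(t_c)=e^{t_c-t_*}>1$, so (b) follows.

Since $0<\operatorname{Im}\log\ell<\pi$ on $\mathbb C_+$, we have $H''>0$ on $(\sigma,\infty)$. Part (a) gives $H\circ G=\mathrm{id}$ and hence $H(t_c)=t_*$. If $H'(t_c)\neq0$, the local inverse of $H$ would continue $G$ past $t_*$ with $G(t)>t$, contrary to the definition of $t_*$. This proves (c). Inverting $H$ at its nondegenerate critical point gives (d). ∎

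Define

$$g(t)=e^{-t}r(t)=e^{-G(t)},\qquad h(t)=e^{-t}\ell(t),\qquad m(t)=-e^tg'(t)=r(t)G'(t).$$

For the half-line solution with $y_0=e^{-t}$, these are $y_1$, the value $y_{-1}$ forced by (5), and $dy_1/dy_0$. We have

$$h(G(t))=e^{-t},\qquad -e^th'(t)=b(t-1)-m(t).\tag{6}$$

Let $t_n=G^n(t)$ be the iterates. By Lemma 3(a), $y_n=e^{-t_n}$ solves (5) for $n\ge1$. Differentiating shows that $\varphi_n=dy_n/dy_0$ satisfies

$$\varphi_0=1,\qquad\varphi_{n+1}=m(t_n)\varphi_n,\qquad \varphi_{n+1}+\varphi_{n-1}=b(t_n-1)\varphi_n\quad(n\ge1).\tag{7}$$

For real $t>t_*$ we have $t_{n+1}-t_n\ge t_c-t_*$. Also $G'$ is bounded at $+\infty$ and $r\to0$ there. Thus $t_n$ grows at most exponentially, while $\varphi_n$ decays faster than any exponential.

**Lemma 4.** *$\operatorname{Im}m\le0$ on $\mathbb C_+$.*

*Proof.* Let $t\in\mathbb C_+$ and apply Lemma 1(a) to (5). Here $K_n>0$ because $\operatorname{Im}r(t_n)<0$, and $\operatorname{Im}t_n\ge\operatorname{Im}t$. Hence

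$$b\operatorname{Im}t\,\sum_{n\ge1}|y_n|^2\le K_0\le|e^{-t}|^2/b.$$

So the holomorphic functions $y_n$ are locally uniformly bounded on $\mathbb C_+$ and tend to $0$. Their derivatives therefore tend to $0$, and so does $\varphi_n$. Apply Lemma 1(a) to (7). ∎

For real $t<t_*$, values of our functions will mean boundary values from $\mathbb C_+$.

**Lemma 5.** *The function $G$ continues holomorphically from $\mathbb C_+$ across $(-\infty,t_*)$. The curve $\Gamma=G((-\infty,t_*))$ is the graph of a smooth function $\eta:(-\infty,t_c)\to(0,\pi)$, and it meets the real axis perpendicularly at $t_c$. Moreover $\operatorname{Im}H<0$ on*

$$U=\{x+iy:\ x<t_c,\ 0<y<\eta(x)\}.$$

*Proof.* Put $L=\log\ell$. For $\operatorname{Im}t\ge0$, the solutions of $H(z)=t$ in $\mathbb C_+$ are the fixed points of $z\mapsto t+L(z)$. This is a self-map of $\mathbb C_+$ and is not an automorphism. By the Schwarz–Pick lemma it has at most one fixed point, and $|L'|<1$ there. For $t\in\mathbb C_+$ the fixed point is $G(t)$.

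Let $I$ be the set of real $t$ for which a fixed point exists. For $t\in I$, the local inverse of $H$ continues $G$ across $t$, and

$$\operatorname{Re}G'(t)=\operatorname{Re}\frac1{1-L'(G(t))}>\frac12,\qquad 0<\operatorname{Im}G(t)=\operatorname{Im}L(G(t))<\pi.\tag{8}$$

So $I$ is open. It is contained in $(-\infty,t_*)$, because $G$ is real on $[t_*,\infty)$. By Lemma 3(d) it contains an interval $(s,t_*)$. Take this interval maximal and suppose $s>-\infty$.

On $(s,t_*)$ the function $G$ is bounded, by (8) and the bound $\operatorname{Re}P\ge\log b$. Also $\operatorname{Im}g<0$ there, and $(\operatorname{Im}g)'=-e^{-t}\operatorname{Im}m\ge0$ by Lemma 4. Thus $\operatorname{Im}g(t)$, and with it $\operatorname{Im}G(t)$, stays away from $0$ as $t\downarrow s$. Any limit point of $G(t)$ solves $H(z)=s$ in $\mathbb C_+$. So $s\in I$, contradicting maximality.

Hence $I=(-\infty,t_*)$. The description of $\Gamma$ follows from (8) and Lemma 3(d). In $\mathbb C_+$, the function $\operatorname{Im}H$ vanishes exactly on $\Gamma$, so it has constant sign on $U$. The sign is negative because $H'<0$ on $(\sigma,t_c)$. ∎

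## 4. The remaining scalar equation

Two half-line solutions fit together across a bond when $H(H(z))=z$. We therefore define

$$\Psi(z)=h(H(z))-e^{-z}=e^{-z}\big(\ell(z)\,\ell(H(z))-1\big),\qquad z\in U.$$

This function is holomorphic by Lemma 5. For real $t$ put

$$F(t)=r(t)-\overline{\ell(t)}=2\operatorname{Re}r(t)-bt\in\mathbb R.$$

**Lemma 6.** *$\Psi$ extends continuously to $\overline U$, and its zeros there have total weight at most $2\pi$.*

*Proof.* **Regularity.** If $\ell(\sigma)=0$, then as $z\to\sigma$ we have $\operatorname{Re}H(z)\to+\infty$ with $\operatorname{Im}H(z)$ bounded. So $h(H(z))\to0$ and $\Psi(z)\to-e^{-\sigma}\neq0$.

At every other boundary point, Lemmas 3 and 5 show that $\Psi$ continues holomorphically, except that at $t_*$ it is a power series in $\sqrt{z-t_*}$. At $t_c$ we use here that $H-t_*$ has a double zero, so that $\sqrt{H-t_*}$ is holomorphic.

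We apply Lemma 2 to $U\cap\{\operatorname{Re}z>-R\}$ for large $R$. Its boundary has four parts.

**The curve $\Gamma$.** As $z\to G(t)$ within $U$, the point $H(z)$ tends to $t$ from below. Hence

$$\Psi(G(t))=\overline{h(t)}-g(t)=-e^{-t}F(t),\qquad t\le t_*.\tag{9}$$

This is real, so the contribution is $0$.

**The interval $(\sigma,t_c)$.** Here $H>t_*$, so $\Psi$ is real and the contribution is $0$.

**The interval $(-R,\sigma)$.** We claim that

$$\Psi(t)=F(t)Q(t),\qquad Q\text{ continuous},\quad\operatorname{Im}Q>0.\tag{10}$$

This bounds the contribution by $\pi$.

For $y\in\mathbb C_+$ let $\hat h(y)=h(-\log y)$. Since $-\log y\in\mathbb C_-$, equation (6) and Lemma 4, conjugated, give $\operatorname{Im}\hat h'<0$. Let $t<t_*$. The points $h(t)$ and $\overline{g(t)}$ lie in $\mathbb C_+$, and

$$h(t)-\overline{g(t)}=-e^{-t}F(t),\qquad \hat h(h(t))=h(H(t)),\qquad\hat h\big(\overline{g(t)}\big)=e^{-t}.$$

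So (10) holds with

$$Q(t)=-e^{-t}\int_0^1\hat h'\big((1-s)\overline{g(t)}+s\,h(t)\big)\,ds.$$

If $t_*\le t<\sigma$, then $\ell(t)<0$, $F(t)>0$ and $\operatorname{Im}H(t)=-\pi$. Thus $e^{-H(t)}<0$ and $\operatorname{Im}\ell(H(t))<0$, which gives $\operatorname{Im}\Psi(t)>0$. Take $Q=\Psi/F$ there.

**The segment from $-R+i\eta(-R)$ down to $-R$.** Since $|r|\le1/b$, we have $\Psi(z)=e^{-z}b^2R^2(1+o(1))$ uniformly on it. In particular $\Psi\not\equiv0$. The contribution is $\eta(-R)+o(1)\le\pi+o(1)$.

Add the four contributions and let $R\to\infty$. ∎

**Proposition 7.** *There are points $\sigma<t_{\rm s}<t_{\rm b}<t_c$ with the following properties.*

*(a) $t_{\rm s}$ is the only zero of $F$, and $F'(t_{\rm s})<0$.*

*(b) $t_{\rm b}$ is the only fixed point of $H$ in $(\sigma,t_c]$, and $H'(t_{\rm b})<-1$.*

*(c) $\Psi<0$ on $(t_{\rm b},t_c]$.*

*Proof.* The function $H$ decreases strictly on $(\sigma,t_c]$, and $H(t_c)=t_*<t_c$. Either $H(\sigma+)=\infty$, or $\sigma=t_*$ and $H(\sigma+)>\sigma$. So $H$ has a unique fixed point $t_{\rm b}\in(\sigma,t_c)$. There $\ell(t_{\rm b})=1$, and $\Psi$ has a zero of weight at least $\pi$.

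Suppose $F(t)=0$ for some $t<t_*$. By (9) and (10), both $t$ and $G(t)$ are zeros of $\Psi$, each of weight at least $\pi$. This contradicts Lemma 6.

Suppose $F(t_*)=0$. Then $\ell(t_*)=r(t_*)>0$ and $H(t_*)=t_c$, so $\Psi$ vanishes at $t_*$ and at $t_c$. The zero at $t_c$ has even order, because $\Psi$ is real on two perpendicular arcs ending there. Its weight is thus at least $\pi$. The zero at $t_*$ has positive weight, and Lemma 6 is again contradicted.

Since $F(t)\to+\infty$ as $t\to-\infty$, we conclude that $F>0$ on $(-\infty,t_*]$.

On $(t_*,\infty)$ we have $F'=2r'-b<0$. Also $F(t_c)<0$, because $r(t_c)<1<\ell(t_c)$. So $F$ has a unique zero $t_{\rm s}$. There $\ell(t_{\rm s})=r(t_{\rm s})\in(0,1)$, which gives $\sigma<t_{\rm s}<t_{\rm b}$ and $H(t_{\rm s})=G(t_{\rm s})$. By (6), $\Psi(t_{\rm s})=0$.

By Lemma 6, $t_{\rm s}$ and $t_{\rm b}$ are the only zeros of $\Psi$, and both are simple. By (9), $\Psi(t_c)<0$. This proves (c), and shows that

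$$0>\Psi'(t_{\rm b})=e^{-t_{\rm b}}\big(1-H'(t_{\rm b})^2\big).$$

As $H'(t_{\rm b})<0$, part (b) follows. ∎

## 5. Proof of Theorem A

### The two solutions

Define

$$t_n=G^{|n|}(t_{\rm s})\quad(n\in\mathbb Z),\qquad\text{or}\qquad t_n=t_{1-n}=G^{n-1}(t_{\rm b})\quad(n\ge1).$$

Both sequences solve (5): at the centre, the equations read $F(t_{\rm s})=0$ and $\ell(t_{\rm b})=1$. They give $v^{\rm s}$ and $v^{\rm b}$.

Conversely, take a positive unimodal solution tending to $0$ at $\pm\infty$. Choose $N$ with $t_n>\max(t_c,1+2/b)$ for all $n\ge N$. The derivative of $-by\log y$ at $y=e^{-t}$ is $b(t-1)$. By the mean value theorem, Lemma 1(b) applies to $e^{-t_{N+n}}-e^{-G^n(t_N)}$. Hence $t_{n+1}=G(t_n)$ for $n\ge N$.

Now move backwards. If $t_n>t_*$ and $t_{n+1}=G(t_n)$, then (5) gives $\ell(t_n)=y_{n-1}/y_n>0$. So $t_n>\sigma$ and $t_{n-1}=H(t_n)$. If moreover $t_n>t_c$, then $t_n\in G((t_*,\infty))$, so $t_{n-1}>t_*$ and $t_n=G(t_{n-1})$. Each such step lowers $t$ by at least $t_c-t_*$. We therefore reach an index $j$ with

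$$t_j\in(\sigma,t_c],\qquad t_{j-1}=H(t_j),\qquad t_{n+1}=G(t_n)>t_c\quad(n\ge j).$$

In the same way there is an index $i$ with $t_i\in(\sigma,t_c]$ and $t_{n-1}=G(t_n)>t_c$ for $n\le i$. Necessarily $i\le j$. After a reflection we may assume $t_i\le t_j$.

If $i=j$, then (5) gives $F(t_j)=0$, and the solution is a shift of $v^{\rm s}$.

If $i<j$, unimodality gives $t_n\le t_j\le t_c$ for $i\le n\le j$. In particular $H(t_j)\le t_j$, so $t_j\ge t_{\rm b}$. Equation (5) at $j-1$ reads

$$e^{-t_{j-2}}=g(t_{j-1})+\Psi(t_j).$$

Suppose $t_j>t_{\rm b}$. Proposition 7(c) gives $t_{j-2}>G(t_{j-1})\ge t_c$. This forces $i=j-1$, and then $t_{j-2}=G(t_{j-1})$, a contradiction. Hence $t_{j-1}=t_j=t_{\rm b}$, and the solution is a shift of $v^{\rm b}$. This proves (a).

### Minimizers in one dimension

Positivity, unimodality and the product structure of minimizers go back to [GH]. We include short proofs.

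Write $M(u)=\|u\|_2^2$. By scaling,

$$J(u)=E_1(u)-\chi_1M(u)+\rho M(u)\log M(u)\ge0$$

for all nonzero $u\ge0$ in $\ell^2$, and $J(w)=0$ at a minimizer $w$.

If $w_n=0$ and a neighbouring value is positive, raising $w_n$ to $\varepsilon$ changes $J$ by $-2\varepsilon(w_{n-1}+w_{n+1})+o(\varepsilon)<0$. So $w>0$. Varying one coordinate now gives $\Delta w+2\rho w\log w+\chi_1w=0$. Thus $v=e^{\chi_1/(2\rho)}w$ solves (3).

Suppose $w_{n-1}\ge w_n<w_{n+1}$ for some $n$. Let $j$ be the last index with $w_j>w_n$. Reversing the block $w_n,\dots,w_j$ changes $E_1$ by

$$-2(w_{n-1}-w_{j+1})(w_j-w_n)\le0.$$

The new sequence is thus a minimizer and solves the same second-order recurrence. It agrees with $w$ to the left of $n$ but not at $n$, which is impossible. So $w$ is unimodal, and $v$ is a shift of $v^{\rm s}$ or $v^{\rm b}$.

For finitely supported $\psi\perp v$ we have $J(w+\varepsilon\psi)=\varepsilon^2\langle\mathcal L\psi,\psi\rangle+o(\varepsilon^2)$, where

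$$(\mathcal L\psi)_n=b(t_n-1)\psi_n-\psi_{n+1}-\psi_{n-1}.$$

By density, $\mathcal L\ge0$ on $v^\perp$ at a minimizer.

At $v^{\rm b}$, take $\varphi$ from (7) with $t=t_{\rm b}$, and put $\psi_n=-\psi_{1-n}=\varphi_{n-1}$ for $n\ge1$. Then $\psi\perp v^{\rm b}$, and $\mathcal L\psi$ is supported on $\{0,1\}$. By (6), the identity $h=e^{-H}$ and Proposition 7(b),

$$\langle\mathcal L\psi,\psi\rangle=2\big(b(t_{\rm b}-1)-m(t_{\rm b})+1\big)=2\big(H'(t_{\rm b})+1\big)<0.$$

So $v^{\rm b}$ does not give a minimizer. Since a minimizer exists, this proves (b) for $d=1$. It also proves the second half of (c).

### Coercivity

As in [DH], coercivity follows from nonnegativity, injectivity and compactness. At $v=v^{\rm s}$, the operator $\mathcal L$ has compact resolvent because $t_n\to\infty$. It satisfies $\mathcal Lv=-bv$, so it leaves $v^\perp$ invariant, and it is nonnegative there.

Let $\mathcal L\psi=0$ with $\psi\in\ell^2$. On each half-line, the Wronskian of $\psi$ with the decaying solution (7) is constant and tends to $0$. Hence $\psi_{\pm1}=m(t_{\rm s})\psi_0$. Since $h-g=-e^{-t}F$, the equation at $0$ becomes

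$$0=\big(b(t_{\rm s}-1)-2m(t_{\rm s})\big)\psi_0=F'(t_{\rm s})\,\psi_0.$$

So $\psi=0$. The lowest eigenvalue of $\mathcal L$ on $v^\perp$ is therefore positive, which completes (c).

### Higher dimensions

Write $w(n,\cdot)=\alpha_nu_n$, with $\alpha_n\ge0$ and nonnegative unit vectors $u_n\in\ell^2(\mathbb Z^{d-1})$. Then

$$E_d(w)=E_1(\alpha)+\sum_n\alpha_n^2E_{d-1}(u_n)+\sum_n\alpha_n\alpha_{n+1}\|u_{n+1}-u_n\|_2^2\ \ge\ \chi_1+\chi_{d-1}.$$

Equality holds exactly when $\alpha$ is a one-dimensional minimizer, hence positive, and all $u_n$ equal the same $(d-1)$-dimensional minimizer. Induction on $d$ proves (b). ∎

## 6. Proof of Theorem B

In this section $g,h,H,F,\Psi,\Gamma$ denote the analogous objects for (4). Put

$$f(z)=2z+k\sin z,\qquad S=\{|\operatorname{Re}z|<\pi\},\qquad S_\pm=\{0<\operatorname{Re}z<\pi\}\cap\mathbb C_\pm .$$

Note that $\operatorname{Im}f'<0$ on $S_+$.

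**Step 1: the half-line problem.** For $w\in2S$, the equation $f(z)=w$ has exactly one solution $\phi(w)\in S$, and it is simple. Indeed, consider the boundary of a tall rectangle $S\cap\{|\operatorname{Im}z|<R\}$. The argument of $f-w$ changes by $2\pi+o(1)$ on each horizontal side. It changes by $-\pi+o(1)$ on each vertical side, where $f(\pm\pi+iy)=\pm2\pi+i(2y-k\sinh y)$.

The map $\phi$ is holomorphic, odd, and real and increasing on the real axis. It sends $2S_+$ into $S_+$, because $f$ preserves both axes and $\phi'(0)>0$. Also $\phi(2x)<x$ on $(0,\pi)$, and $|\phi(w)|\le\max(C,|w|/2)$ for some constant $C$.

Set $g_0=0$ and $g_{N+1}(z)=\phi\big(z+g_N(g_N(z))\big)$. By induction $|g_N(z)|\le\max(C,|z|)$, and on $[0,\pi)$ the $g_N$ are nondecreasing functions with $g_N(x)\le g_{N+1}(x)\le x$. By Vitali's theorem they converge to a nonconstant odd holomorphic map $g:S\to S$, real on the real axis, with

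$$g(S_+)\subset S_+,\qquad |g(z)|\le\max(C,|z|),\qquad f(g(z))=z+g(g(z)).\tag{11}$$

On $(0,\pi)$ we have $g(x)<x$, since equality would give $f(x)=2x$. So the iterates $g^n$ tend to $0$ there, and hence locally uniformly on $S$. Lemma 1(a), applied to $y_n=(g^n)'(z)$, gives $\operatorname{Im}g'\ge0$ on $S_+$. Thus $h=f-g$ satisfies

$$h\circ g=\mathrm{id},\qquad\operatorname{Im}h'<0\ \text{ on }S_+.\tag{12}$$

As $S_+$ is convex, $h$ is injective on $S_+$. Letting $\operatorname{Im}z\downarrow0$ shows that $g$ is convex and $h$ is strictly concave on $(0,\pi)$.

**Step 2: continuation.** Let $c=g(\pi-)$. We have $g'\cdot(f'(g)-g'(g))=1$. If $c=\pi$, this identity shows that $g'$ has a finite positive limit $\mu$ at $\pi$, with $\mu+1/\mu=2-k$. That is impossible, so $c<\pi$.

Now $h(c)=\pi$ and $h(\pi-)=2\pi-c>\pi$. By concavity, $h'(c)>0$, $h<\pi$ on $(0,c)$, and $h>\pi$ on $(c,\pi)$.

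By (12), for fixed $x\in(0,\pi)$ the function $\operatorname{Re}h(x+iy)$ increases strictly in $y>0$, and it tends to $+\infty$. So $\Gamma=\{z\in S_+:\operatorname{Re}h=\pi\}$ is a smooth graph over $(0,c)$. It meets the real axis perpendicularly at $c$. Its height tends to infinity as $x\to0$, because $\operatorname{Re}h=0$ on the imaginary axis.

By injectivity and (11), $h$ maps $\Gamma$ bijectively onto $\pi+i(0,\infty)$. Local inverses of $h$, together with conjugation, therefore continue $g$ holomorphically across the line $\operatorname{Re}z=\pi$. The function $\gamma(y)=g(\pi+iy)$, $y>0$, parametrizes $\Gamma$.

Put $H=2\pi-h$. Then $H(c)=\pi$ and $H(\pi)=c$, so $H$ has a fixed point $a\in(c,\pi)$. Moreover

$$H\big(\overline{\gamma(y)}\big)=\pi+iy,\qquad H(\pi+iy)=\overline{\gamma(y)}+iF(y),\tag{13}$$

where $F(y)=2\operatorname{Im}\gamma(y)+k\sinh y-2y$.

**Step 3: the function to be counted.** For large $R$, let $z_R$ be the first point of $\Gamma$, starting from $c$, at height $R$. Let $\Omega$ be bounded by $[c,\pi]$, $[\pi,\pi+iR]$, $[\pi+iR,z_R]$ and the arc of $\Gamma$ from $z_R$ to $c$. On $\overline\Omega$ we have $\operatorname{Re}H\le\pi$.

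Let $\Pi$ be the nearest-point projection onto $\overline{S_-}$, and define the continuous function

$$\Psi(z)=H(\Pi H(z))-z,\qquad z\in\overline\Omega.$$

It has the following property:

$(*)$ If $\Pi H(z)$ is purely imaginary, then $\operatorname{Re}\Psi(z)>0$. If $\Pi H(z)$ is real and $\operatorname{Im}z>0$, then $\operatorname{Im}\Psi(z)<0$.

Hence, near a nonreal zero, the projection is inactive and $\Psi=H\circ H-\mathrm{id}$ is holomorphic.

The same holds near a real zero $z<\pi$. Indeed, $H\ge\pi$ on $[0,c]$, so such a zero has $H(z)>c=H(\pi)$. Convexity gives $H'(z)<0$, so nearby points of $\overline\Omega$ are mapped into $\overline{S_-}$.

It also holds near the zero $\pi$ if $H'(\pi)<0$. Otherwise $A=H'(c)H'(\pi)\le0$, and

$$\Psi(\pi+\zeta)=-(1-A)\operatorname{Re}\zeta-i\operatorname{Im}\zeta+O(|\zeta|^2).$$

This zero is isolated, and the proof of Lemma 2 applies to it with weight $\pi/2$.

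**Step 4: the count.** The function $\Psi$ is real on $[c,\pi]$. By (13), $\Psi(\gamma(y))=-iF(y)$ is purely imaginary. These two sides contribute $0$.

On the vertical side put $\tilde F=\min(F,\operatorname{Im}\gamma)$. By (13),

$$\Psi(\pi+iy)=H(\bar\gamma+i\tilde F)-H(\bar\gamma)=\tilde F\,Q,\qquad Q=i\int_0^1H'(\bar\gamma+is\tilde F)\,ds.$$

By (12), $\operatorname{Im}H'<0$ on $S_-$, so $\operatorname{Re}Q>0$. Also $\tilde F(R)>0$ for large $R$.

On the top side, $H(z)=-k\sin z+O(R)$. Where $\operatorname{Re}z\ge\pi/4$, this gives $\operatorname{Re}H<0$ or $\operatorname{Im}H>0$, so $(*)$ applies. Follow $\arg Q$ up the vertical side, and then $\arg\Psi$ along this part of the top. The argument starts at a value at least $-\pi/2$ and stays in $(-\pi,\pi/2)$. The joint contribution is at most $\pi$.

On the rest of the top side, $w=\Pi H(z)$ has $\operatorname{Im}w\le-c_1e^R$ for a constant $c_1>0$, and $\operatorname{Re}w$ goes from $0$ to $\pi$. By (11), $\Psi=\frac{ik}2e^{iw}(1+o(1))$. The contribution is $\pi+o(1)$.

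The total weight is therefore at most $2\pi+o(1)$. The zeros $c$, $\pi$ and $a$ have weights at least $\pi/2$, $\pi/2$ and $\pi$. Consequently there are no other zeros, and $c$ and $a$ are simple zeros of $H\circ H-\mathrm{id}$.

**Step 5: kinks.** Shift a kink so that $x_0<\pi\le x_1$. Since $f'>2$ on $(0,\pi/2)$, Lemma 1(b) gives $x_{n-1}=g(x_n)$ for very negative $n$. This relation implies $x_{n+1}=h(x_n)$. If $x_{n+1}\le\pi$, it follows that $x_n\le c$ and $x_n=g(x_{n+1})$. So $x_{n-1}=g(x_n)$ whenever $x_n\le\pi$.

The same applies to the kink $2\pi-x_{1-n}$. Hence

$$x_1=h(x_0),\qquad x_0=H(2\pi-x_1).\tag{14}$$

Thus $x_0\in[c,\pi)$ is a zero of $\Psi$, so $x_0=c$ or $x_0=a$. Conversely, the pairs $(x_0,x_1)=(c,\pi)$ and $(a,2\pi-a)$ generate kinks which, up to a shift, have the stated symmetries.

In the coordinates $(x_0,x_1)$, the two curves in (14) are pieces of the unstable and stable manifolds. They are tangent at an intersection exactly when $(H\circ H)'(x_0)=1$. Step 4 excludes this at both $c$ and $a$. ∎
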